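\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem*{remarks}{Remarks}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbb E}\newcommand{\OO}{\mathcal O}\newcommand{\X}{\mathcal X}
\newcommand{\Nm}{\mathrm N}\newcommand{\AP}{\mathrm{AP}}\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lessapprox}\newcommand{\ga}{\gtrapprox}
\newcommand{\hh}{\mathbf h}\newcommand{\rr}{\mathbf r}\newcommand{\sv}{\mathbf s}

\title{Primes of the form $x^2+ny^2$ with both coordinates in thin sets}
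\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A,B\subseteq\{1,\dots,N\}$ be arbitrary. We show that if at least $N^{2-\delta}$ of the values of $x^2+ny^2$ on $A\times B$ have no small prime factor, then the expected proportion of these are prime. In particular there are primes $p^2+4q^2$ with both $p$ and $q$ confined to polynomially thin sets of primes. We also prove the Green--Sawhney asymptotic for primes $p^2+nq^2$ with an error term saving any power of the logarithm.

There are two main ingredients. Divisor sums at level $1/2$ are estimated using mixing on a Bianchi manifold, and Type II sums are estimated by degree lowering, with no inverse theorem for the Gowers norms.
\end{abstract}

\maketitle

\section{Introduction}

We prove that on a product set which is not too thin, the form $x^2+ny^2$ takes prime values as often as its almost prime values predict. Write $[N]=\{1,\dots,N\}$, and let $\omega$ be Buchstab's function.

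\begin{theorem}\label{main}
Let $n\ge1$ be an integer, and let $u>2$ and $\eps>0$. There is $\delta>0$ such that the following holds for all large $N$ and all $A,B\subseteq[N]$. Let $\Phi(A,B)$ be the number of $(x,y)\in A\times B$ for which $x^2+ny^2$ has no prime factor up to $N^{2/u}$, and let $\pi(A,B)$ be the number for which it is prime. If $\Phi(A,B)\ge N^{2-\delta}$, then
\[\Big|\frac{\pi(A,B)}{\Phi(A,B)}-\frac1{u\omega(u)}\Big|\le\eps .\]
\end{theorem}

\begin{remarks}
The number $1/u\omega(u)$ is the limiting proportion of primes among all integers up to $N^2$ with no prime factor up to $N^{2/u}$. Nothing is assumed about the structure of $A$ or $B$; all local obstructions are recorded by $\Phi(A,B)$. The value of $\delta$ produced by the proof is extremely small.

Since $A$ and $B$ may be progressions to a modulus which is a small power of $N$, the statement is sensitive to Siegel zeros. We use their nonexistence, a consequence of the recent preprint \cite{OAI}. This enters only in Lemma \ref{gallagher}, and Theorems \ref{control} and \ref{gpc} do not depend on it.
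\end{remarks}

When $u$ is large, an ordinary sieve bounds $\Phi(A,B)$ from below. This gives, for instance, the following.

\begin{corollary}\label{thin}
Let $n\equiv0$ or $4\pmod 6$ and $0<\theta\le\frac12$. There is $\delta>0$ such that the following holds for large $N$. Let $A,B\subseteq[N]$ be sets of primes, each of size at least $N^{1-\delta}$, and suppose that
\begin{equation}\label{level}\sum_{d\le N^\theta}\tau(d)\max_{(a,d)=1}\Big||A\cap(a+d\Z)|-\frac{|A|}{\varphi(d)}\Big|\le\frac{|A|}{(\log N)^2}.\end{equation}
Then $p^2+nq^2$ is prime for $\gg|A||B|/\log N$ pairs $(p,q)\in A\times B$.
\end{corollary}

By the Bombieri--Vinogradov theorem, $A$ may consist of all primes up to $N$. So for all but $O(N^{1-\delta})$ primes $q\le N$ there is a prime $p\le N$ with $p^2+nq^2$ prime. By \cite{HI}, $A$ may also consist of the primes in $(N-N^{1-\delta/2},N]$. At the same time $B$ may consist of the primes in another such interval, or of the primes missing a digit in a large base \cite{May}.

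Behind Theorem \ref{main} is a bilinear estimate with polynomial bounds. For $f:\Z\to\C$ put $\|f\|_{\AP}=N^{-1}\sup_P|\sum_{x\in P}f(x)|$, the supremum being over arithmetic progressions.

\begin{theorem}\label{control}
There are $c,C>0$, depending only on $n$, such that for all $1$-bounded $f,g$ supported on $[N]$,
\[\sum_{x,y}f(x)g(y)\Lambda(x^2+ny^2)\ll N^2(\log N)^C\big(\min(\|f\|_{\AP},\|g\|_{\AP})+N^{-1}\big)^c .\]
\end{theorem}

The same method sharpens the theorem of Green and Sawhney \cite{GS}, where the saving is $(\log\log N)^2/\log N$. Let $\sigma_p$ be the proportion of $(x,y)\in(\mathbf F_p^*)^2$ with $x^2+ny^2\ne0$, and put $\kappa_n=\lim_{P\to\infty}\prod_{p\le P}\sigma_p(1-1/p)^{-1}$.

\begin{theorem}\label{gpc}
For every $A>0$,
\[\sum_{x,y\le N}\Lambda(x)\Lambda(y)\Lambda(x^2+ny^2)=\kappa_nN^2+O_{n,A}\big(N^2(\log N)^{-A}\big).\]
\end{theorem}

\subsection{Prior results}
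Most work on primes $x^2+y^2$ restricts one coordinate and leaves the other free. Fouvry and Iwaniec \cite{FoI} allowed $y$ to lie in any set of density $(\log N)^{-A}$. Particular thin sets were treated by Friedlander and Iwaniec \cite{FI98}, Heath-Brown and Li \cite{HL} and Pratt \cite{Pr}. Merikoski \cite{Mer} allowed $y$ to lie in an arbitrary set of density $N^{-\delta}$, and obtained asymptotics in many cases for $\delta<1/5$, a far larger range than ours.

Green and Sawhney \cite{GS} made both coordinates prime, settling a conjecture of Friedlander and Iwaniec \cite{FI22}. Achenjang and Woo \cite{AW} extended this to any number of linear forms, with the same error term. These arguments need an upper bound sieve for the coordinates, and they rest on the quasipolynomial inverse theorem \cite{LSS}. Neither tool is available for general sets of density $N^{-\delta}$. We know of no earlier result in which both coordinates lie in polynomially thin sets without special structure.

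\subsection{Outline of the argument}
We work in $\Q(\sqrt{-n})$, with ideals of norm up to $X\asymp N^2$. Heath-Brown's identity produces Type I sums of small level, Type II sums with a variable in $[X^\epsilon,X^{1/2-\epsilon}]$, and sums with two smooth variables near $X^{1/2}$.

Estimating the last kind with weights $f(x)g(y)$ is a problem raised in \cite[Section 1.2]{GS}. That paper avoids it by an upper bound sieve, and work of Ford and Maynard \cite{FM} shows that it cannot simply be ignored. We solve it with a power saving. (We do not treat the stronger version with absolute values.) After a Fourier transform, the task is to show that the complex Farey fractions form a quasirandom matrix whose rows and columns are indexed by real and imaginary parts. This can be tested on small submatrices, where it follows from mixing of two commuting unipotent flows. The link between Farey fractions and horospheres is well known, see \cite{Mar}, and the combination of differencing with mixing is in the spirit of Venkatesh \cite{Ven}.

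For Type II sums we begin as in \cite{GS}, using concatenation \cite{KKL} to obtain control by some Gowers norm. We then apply the degree lowering method of Peluse \cite{Pel} and Peluse--Prendiville \cite{PP}. The key point is to difference the long variable in the horizontal direction only. Then $f$ comes to depend only on the first coordinate of the short variable, and $g$ only on the second, and in this larger class of sums all obstructions are still major arcs. We often replace a function by its dual, a device called stashing in \cite{Man}.

These estimates reduce everything to products of progressions, and they are uniform under twisting by Hecke characters. Using a log-free zero density estimate in the manner of Gallagher \cite{Gal}, we then construct a nearly constant function whose product with $\Lambda$ is distributed in progressions like the almost primes. This proves Theorem \ref{main}.

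\subsection{Organization}
Sections \ref{s2} and \ref{s3} set up the argument and reduce Theorem \ref{control} to two propositions, which are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} contains the proofs of the other results.

\subsection{Notation}
Constants may depend on $n$, and in Section \ref{s6} on $u$. The letter $c$ denotes a small positive constant which may change from line to line. We put $X=(n+1)N^2$, $\mathcal L=\log N$, $[\pm T]=\Z\cap[-T,T]$ and $e(t)=e^{2\pi it}$. For $f$ on $\Z$ or $\Z^2$ we write $\hat f(\theta)=\sum_xf(x)e(\theta\cdot x)$ and $\Delta_hf(x)=f(x)\overline{f(x+h)}$. Iterated differences are written $\Delta_\hh$, and $\|f\|_{U^s}^{2^s}=\sum_{x,h_1,\dots,h_s}\Delta_\hh f(x)$. A \emph{bump function} is a smooth function supported in a fixed compact subset of $(0,\infty)$ whose $j$th derivative is $O_j(1)$.

\section{Number fields and weight functions}\label{s2}

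Let $K=\Q(\sqrt{-n})\subset\C$ have ring of integers $\OO$ and discriminant $\Delta$, so that $2n\OO\subseteq\Z[\sqrt{-n}]$. We use $\Lambda,\mu,\tau,\varphi$ also for the usual functions on nonzero ideals, and $\Nm$ for the norm. We write $\Lambda'$ for the restriction of $\Lambda$ to prime ideals.

\emph{Weights.} A weight is a function of $v=x+y\sqrt{-n}$ with $x,y\in[N]$. A function on ideals gives a weight by evaluation at $(v)$. The weight $\Lambda$ agrees with $\Lambda(x^2+ny^2)$ outside $N^{1+o(1)}$ points. Put
\[\|w\|_\square=N^{-2}\sup_{|f|,|g|\le1}\Big|\sum_{x,y}f(x)g(y)w(v)\Big|,\]
and define $\|w\|_{\AP}$ in the same way with $f,g$ indicators of progressions. Call $w$ \emph{negligible} if $\|w\|_\square\ll N^{-c}$, and \emph{tame} if all row and column sums of $|w|$ are $\ll N\mathcal L^{O(1)}$.

For tame $w$ and $1\le T\le N/2$, a pair of progressions one of which has fewer than $N/T$ elements contributes $O(\mathcal L^{O(1)}/T)$ to $\|w\|_{\AP}$. The product of any other pair has the form
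\begin{equation}\label{box}(\text{a rectangle})\cap(\text{a union of classes modulo }m\OO),\qquad m\ll T^2 .\end{equation}

\emph{Additive characters.} For $\theta\in\C$ put $e_\theta(v)=e(2\operatorname{Im}(\theta v)/|\Delta|^{1/2})$. This identifies $\C/\OO$ with the dual of $\OO$. For $\kappa\in K/\OO$, the ideal $\mf q_\kappa=\{q\in\OO:q\kappa\subseteq\OO\}$ is the largest on which $e_\kappa$ is trivial. We have
\begin{equation}\label{orth}1_{\mf m\mid v}=\frac1{\Nm\mf m}\sum_{\mf q_\kappa\mid\mf m}e_\kappa(v),\qquad c_{\mf q}(v):=\sum_{\mf q_\kappa=\mf q}e_\kappa(v)=\sum_{\mf d\mid\mf q,\ \mf d\mid v}\mu(\mf q/\mf d)\Nm\mf d .\end{equation}

\emph{Hecke characters.} We regard a unitary Hecke character $\psi$, possibly of infinite order, as a primitive completely multiplicative function on ideals. If its conductor is $\mf m$, then $\psi((v))=\chi(v)(v/|v|)^\ell|v|^{2it}$ with $\chi$ periodic modulo $\mf m$. Its \emph{size} is $C(\psi)=\Nm\mf m\,(1+|\ell|)(1+|t|)$.

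\begin{lemma}\label{twist}
We have $\|\psi w\|_\square\ll C(\psi)^2\mathcal L\,\|w\|_\square$.
\end{lemma}
\begin{proof}
Splitting $x$ and $y$ into classes modulo $\Nm\mf m$ removes $\chi$. The remaining factor is $x^{2it}G(\log y-\log x)$, where $|G|\le1$ and $G'\ll|\ell|+|t|$. Cut $G$ off smoothly outside $[-\mathcal L,\mathcal L]$. Its Fourier transform then has $L^1$ norm $\ll\|G\|_2+\|G'\|_2$, and Fourier inversion separates $x$ from $y$.
\end{proof}

\section{Main proof framework}\label{s3}

We fix a small constant $\epsilon>0$, to be chosen in Section \ref{s43}.

\begin{definition}
A \emph{Type II weight} is a convolution $\alpha*\beta$ of functions on ideals, both bounded by $\tau^{O(1)}$, with $\alpha$ supported on $X^\epsilon\ll\Nm\mf a\ll X^{1/2-\epsilon}$. A weight is \emph{decomposable} if it is the sum of a negligible weight and a linear combination (possibly an integral) of Type II weights with total mass $\mathcal L^{O(1)}$.
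\end{definition}

Type II weights are closed under multiplication by Hecke characters. So, by Lemma \ref{twist}, a decomposable weight stays decomposable, with uniform constants, when multiplied by a character of size at most $N^c$.

\begin{proposition}\label{typeII}
If $w$ is a Type II weight and $f,g$ are $1$-bounded and supported on $[N]$, then
\begin{equation}\label{ctl}\sum_{x,y}f(x)g(y)w(v)\ll N^2\mathcal L^{O(1)}\big(\min(\|f\|_{\AP},\|g\|_{\AP})+N^{-1}\big)^c .\end{equation}
\end{proposition}

\begin{proposition}\label{decomp}
The following weights are decomposable.
\begin{enumerate}
\item[(i)] $\sum_{\mf d\mid v}\alpha(\mf d)$, where $|\alpha|\le\tau^{O(1)}\mathcal L^{O(1)}$ and $\alpha$ is supported on $\Nm\mf d\ll X^\epsilon$.
\item[(ii)] The convolution of $k=O(1)$ functions $\Lambda(\mf a)V_i(\Nm\mf a/M_i)$, where the $V_i$ are bump functions.
\end{enumerate}
\end{proposition}

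By linearity, \eqref{ctl} holds for every decomposable weight. A dyadic partition of unity and part (ii) show that $\Lambda$ is decomposable, which proves Theorem \ref{control}. We also need the following consequence.

\begin{corollary}\label{stash}
If $w$ is tame and decomposable, then $\|w\|_\square\ll\mathcal L^{O(1)}(\|w\|_{\AP}+N^{-1})^c$.
\end{corollary}
\begin{proof}
Suppose that $|\sum f(x)g(y)w(v)|=\eta N^2$ with $\eta\ge N^{-c}$. The function $f^*(x)=N^{-1}\sum_yg(y)w(v)$ is bounded by $\mathcal L^{O(1)}$, and
\[\sum_{x,y}\overline{f^*(x)}g(y)w(v)=N\sum_x|f^*(x)|^2\ge\eta^2N^2.\]
So \eqref{ctl} gives $\|f^*\|_{\AP}\gg(\eta/\mathcal L)^{O(1)}$. This says that $f$ can be replaced by the indicator of a progression, at the cost of replacing $\eta$ by $(\eta/\mathcal L)^{O(1)}$. Now do the same for $g$.
\end{proof}

\section{Type I sums up to and across $X^{1/2}$}\label{s4}

\subsection{Below the middle}

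\begin{lemma}\label{LS}
Suppose that $\rho(\kappa)\ll N^{o(1)}/\Nm\mf q_\kappa$, and that $\rho$ is supported on $X^\epsilon\le\Nm\mf q_\kappa\ll X^{1/2-\epsilon}$. Then $\sum_{\kappa\in K/\OO}\rho(\kappa)e_\kappa$ is negligible.
\end{lemma}
\begin{proof}
Restrict to $Q/2<\Nm\mf q_\kappa\le Q$. Write $e_\kappa(v)=e(\theta_1x+\theta_2y)$, and let $s_j\le Q$ be the denominator of $\theta_j$. Since $e_\kappa$ is trivial on $2ns_1s_2\OO$, we have $\max(s_1,s_2)\gg Q^{1/4}$.

We claim that a fraction of denominator $s$ occurs as $\theta_1$ for at most $N^{o(1)}Q/s$ values of $\kappa$ with $\Nm\mf q_\kappa\le Q$. Write $\mf q_\kappa=r\mf q'$ with $r\in\Z_{>0}$ maximal. Then $\OO=\Z+\mf q'$, and $1$ has order $r\Nm\mf q'$ in $\OO/\mf q_\kappa$. Hence $s\mid r\Nm\mf q'$, and at most $r$ characters of $\OO/\mf q_\kappa$ take a given value at $1$. Also $e_\kappa$ is trivial on $rs\Z+rs\mf q'=rs\OO$, so $\Nm\mf q'\mid s$. There are therefore $N^{o(1)}$ choices of $\mf q'$. For each, the sum of the multiples $r\le(Q/\Nm\mf q')^{1/2}$ of $s/\Nm\mf q'$ is at most $Q/s$. This proves the claim. It holds for $\theta_2$ as well, since $\kappa\mapsto\kappa\sqrt{-n}$ is $n$-to-one and does not increase $\Nm\mf q_\kappa$.

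The large sieve, applied to dyadic ranges of $s_1$, now gives
\[\sum_{\kappa:\ s_1\ge S}|\hat f(\theta_1)|^2\ll N^{2+o(1)}Q\big(S^{-1}+Q/N\big)\]
for $1$-bounded $f$ on $[N]$, and similarly for $g$. By Cauchy--Schwarz, our range of $\kappa$ contributes $\ll N^{o(1)}(Q^{-1/4}+Q/N)^{1/2}$ to the norm $\|\cdot\|_\square$.
\end{proof}

\subsection{Farey fractions and mixing}
For an ideal $\mf d$ put $\mf q_{\kappa,\mf d}=\mf q_\kappa/(\mf q_\kappa,\mf d)=\{q\in\OO:q\kappa\subseteq\mf d^{-1}\}$.

\begin{proposition}\label{farey}
There are $\sigma,k>0$, depending only on $K$, with the following property. Let $V$ be smooth and supported on $[\frac12,2]$. Suppose that $\Nm\mf d\le T\le N$ and $N/T\le Q\le NT$. Then
\[\Big\|\frac1Q\sum_{\kappa\in K/\OO}V(\Nm\mf q_{\kappa,\mf d}/Q)\,e_\kappa\Big\|_\square\ll\|V\|_{C^k}T^kN^{-\sigma}.\]
\end{proposition}

We use exponential mixing (\cite{Moo}; see \cite[Corollary 3.5]{KM}) in the following form. Let $\Gamma$ be a lattice in $G=\mathrm{SL}_2(\C)$, and give $Y=\Gamma\backslash G$ its invariant probability measure. Define $C^k$ norms using left-invariant derivatives. There are $k$ and $\sigma_0\in(0,\frac12)$ such that for $\Psi_1,\Psi_2\in\C+C_c^\infty(Y)$ and $\gamma\in G$,
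\begin{equation}\label{mix}\int_Y\Psi_1(y\gamma)\Psi_2(y)\,dy=\int\Psi_1\int\Psi_2+O\big(\|\gamma\|^{-\sigma_0}\|\Psi_1\|_{C^k}\|\Psi_2\|_{C^k}\big).\end{equation}

\begin{proof}[Proof of Proposition \ref{farey}]
\textbf{Step 1: Passing to frequency space.} For $\theta=t_1+it_2$ we have $e_\theta(v)=e(c_1t_2x)e(c_2t_1y)$, where $c_1=2|\Delta|^{-1/2}$ and $c_2=c_1\sqrt n\in\Z$. Let $\phi(\theta)=\phi_0(t_1)\phi_0(t_2)$, where $\phi_0\ge0$ is smooth and even, with integral $1$ and sufficiently small support. Then $\int_\C e_\theta(v)N^2\phi(N(\theta-\kappa))\,d\theta$ equals $e_\kappa(v)$ times a function of $x$ times a function of $y$, both with values in $[\frac12,1]$. We absorb these into $f$ and $g$. It then suffices to bound $Q^{-1}\E_\theta\,\hat g(c_2t_1)\hat f(c_1t_2)E(\theta)$, where
\[E(\theta)=\sum_{\kappa\in K}V(\Nm\mf q_{\kappa,\mf d}/Q)\,\phi(N(\theta-\kappa))\]
and $\theta$ is uniform on $\C/\Z[\sqrt{-n}]=\R/\Z\times i(\R/\sqrt n\Z)$. The functions $\hat f,\hat g$ have mean zero and $L^2$ norm $O(N^{1/2})$. Write $\|E_0\|$ for the supremum of $|\E_\theta A(t_1)B(t_2)E_0(\theta)|$ over $A,B$ of $L^2$ norm $1$. It is enough to show that $\|E_0\|\ll\|V\|_{C^k}T^{O(1)}Q^{-c}$, where $E_0$ is $E$ minus a suitable constant.

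\textbf{Step 2: A function of lattices.} Choose $d\in K^*$ such that $\mf c=d\mf d^{-1}$ belongs to a fixed set of representatives for the class group, so $1\ll|d|^2\ll T$. Let $\Gamma\le G$ be the stabiliser of the lattice $\mathsf L=\OO\oplus\mf c$ of row vectors. There are finitely many possibilities for $\Gamma$, all commensurable with $\mathrm{SL}_2(\OO)$.

Let $\ell$ be a complex line, other than the second axis, which meets $\mathsf L\gamma$ nontrivially. Write $s_\ell$ for its slope. Write $A_\ell$ for the covolume, relative to $\OO$, of the projection of $\ell\cap\mathsf L\gamma$ to the first coordinate. Put
\[\Psi(\Gamma\gamma)=\sum_\ell V(A_\ell)\,\phi\Big(\frac{Ns_\ell}{Qd}\Big),\qquad \mathsf u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad \mathsf a=\begin{pmatrix}Q^{-1/2}&0\\0&Q^{1/2}\end{pmatrix}.\]
The image of the line through $(1,-d\kappa)$ under $\mathsf u(d\theta)\mathsf a$ has $A_\ell=\Nm\mf q_{\kappa,\mf d}/Q$ and $s_\ell=Qd(\theta-\kappa)$. Hence $E(\theta)=\Psi(\Gamma\mathsf u(d\theta)\mathsf a)$.

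On a contributing line, $s_\ell\ll T^2$ and the shortest lattice vector has first coordinate of modulus $\asymp1$. Two independent lattice vectors have determinant in $\mf c\setminus\{0\}$. So the contributing slopes are $\gg1$ apart, and there are $O(T^4)$ of them. Also, if any line contributes then all nonzero lattice vectors have length $\gg T^{-2}$, so $\Psi$ has compact support. Right multiplication by $(h_{ij})$ sends $(A,s)$ to $\big(A|h_{11}+sh_{21}|^2,\ (h_{12}+sh_{22})/(h_{11}+sh_{21})\big)$. It follows that $\|\Psi\|_{C^k}\ll_k\|V\|_{C^k}T^{O_k(1)}$. Put $\Psi_0=\Psi-\int\Psi$ and $E_0=E-\int\Psi$.

\textbf{Step 3: Equidistribution.} For $\Xi\in\C+C_c^\infty(Y)$ we have
\begin{equation}\label{equi}\E_\theta\,\Xi(\Gamma\mathsf u(d\theta)\mathsf a)=\int\Xi+O(Q^{-c}\|\Xi\|_{C^k}).\end{equation}
This is Margulis's thickening argument. The point $d\theta$ is uniform on $\C/\mf c$. Choose $b$ at random, with a smooth density, from the $r$-neighbourhood of the identity in the lower triangular subgroup. Then $\Gamma\mathsf u(d\theta)b$ has a density on $Y$ of $C^k$ norm $r^{-O(1)}$. Since $\mathsf a^{-1}b\mathsf a$ is within $O(r)$ of the identity, inserting $b$ before $\mathsf a$ changes the left side of \eqref{equi} by $O(r\|\Xi\|_{C^1})$. Now apply \eqref{mix}, with $r$ a small negative power of $Q$.

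\textbf{Step 4: Small submatrices.} Let $h_j,h_j'$ be uniform on $[0,R_j]$ for $j=1,2$, where $1\le R_1\le R_2$. In $\E_\theta A(t_1)B(t_2)E_0(\theta)$, shift $\theta$ by $(h_1+ih_2)/(Q|d|)$ and average over $h_1,h_2$. For fixed $\theta$ this is a bilinear form in $h_1,h_2$, and the fourth power of its norm is at most its $4$-cycle sum. Apply Cauchy--Schwarz in $\theta$, using the independence of $t_1$ and $t_2$ to remove $A$ and $B$. The shift acts on $Y$ as right multiplication by $\mathsf u(\zeta(h_1+ih_2))$, where $\zeta=d/|d|$. We obtain
\[\|E_0\|^4\le\E_{h_1,h_1',h_2,h_2'}\E_\theta\,\Theta\big(y_\theta\mathsf u(i\zeta h_2)\big)\overline{\Theta\big(y_\theta\mathsf u(i\zeta h_2')\big)},\]
where $y_\theta=\Gamma\mathsf u(d\theta)\mathsf a$ and $\Theta(y)=\Psi_0(y\mathsf u(\zeta h_1))\overline{\Psi_0(y\mathsf u(\zeta h_1'))}$.

Translation by $\mathsf u(z)$ increases $C^k$ norms by at most $O((1+|z|)^{O(1)})$. Use \eqref{equi} to replace $\E_\theta$ by the integral over $Y$. Then use \eqref{mix} to replace that integral by $|\int\Theta|^2$, and \eqref{mix} again to bound $\int\Theta$. This gives
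\[\|E_0\|^4\ll\|\Psi\|_{C^k}^4\big(R_2^{O(1)}Q^{-c}+R_1^{O(1)}R_2^{-\sigma_0}+R_1^{-2\sigma_0}\big).\]
Take $R_2$ to be a small power of $Q$, and $R_1$ a small power of $R_2$.
\end{proof}

\subsection{Proof of Proposition \ref{decomp}}\label{s43}
Fix $\epsilon=\min(\frac1{100},\frac\sigma{20k})$, with $\sigma,k$ from Proposition \ref{farey}.

(i) Let $\mf p$ run over prime ideals with norm in $(X^{2\epsilon},2X^{2\epsilon}]$, and put $\lambda=\sum1/\Nm\mf p\asymp1/\mathcal L$. The weight $\lambda^{-1}\sum_{\mf d,\mf p}\alpha(\mf d)1_{\mf{dp}\mid v}$ is $\mathcal L^{O(1)}$ times a Type II weight. Expand it and the given weight using \eqref{orth}. The coefficients of $e_\kappa$ agree unless some $\mf p$ divides $\mf q_\kappa$, so the difference is negligible by Lemma \ref{LS}.

(ii) Let $\mu_0$ be the restriction of $\mu$ to norms at most $X^{1/3}$. On norms at most $X$, Heath-Brown's identity \cite{HB} reads
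\[\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_0^{*j}*1^{*(j-1)}*\log\Nm .\]
Apply this to each factor. Separate the variables inside each $V_i$ by Mellin inversion, and localise every variable by a smooth dyadic partition of unity. All bounds below are polynomial in the Mellin variables, and the Mellin transforms decay rapidly, so we suppress these variables. We are left with $\mathcal L^{O(1)}$ convolutions of $O(1)$ bounded functions, supported on norms in $[L_j/2,2L_j]$ with $\prod L_j\ll X$. Any factor with $L_j>2X^{1/3}$ has the form $U(\Nm\mf a/L_j)$ with $U$ smooth.

If $\prod L_j\le X^{1-\epsilon}$ then the convolution is negligible by the divisor bound. If some subproduct lies in $[X^\epsilon,X^{1/2-\epsilon}]$ then it is a Type II weight. Otherwise the $L_j<X^\epsilon$ have product less than $X^\epsilon$, and there are one or two further $L_j$, which exceed $X^{1/2-\epsilon}$. Let $\alpha$ be the convolution of the small factors. Remove the smooth cutoff on the last large variable by Mellin inversion. This introduces a factor $|v|^{2it}$, which is harmless by Lemma \ref{twist}, and twists the other coefficients by $\Nm^{-it}$.

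With one large variable we are now in case (i). With two, we have $X^{1/2-\epsilon}<L\ll X^{1/2+\epsilon}$ and the weight
\[\sum_{\mf d,\mf a}\alpha(\mf d)U(\Nm\mf a/L)1_{\mf{ad}\mid v}=\sum_{\mf d,\mf e}\frac{\alpha(\mf d)}{\Nm\mf d\,\Nm\mf e}\cdot\frac1Q\sum_\kappa V(\Nm\mf q_{\kappa,\mf d}/Q)e_\kappa(v).\]
Here we used \eqref{orth} and wrote $\mf a=\mf e\,\mf q_{\kappa,\mf d}$, $Q=L/\Nm\mf e$ and $V(s)=U(s)/s$.

The terms with $\Nm\mf e\le X^{3\epsilon}$ are negligible by Proposition \ref{farey}, with $T\asymp X^{4\epsilon}$. The others sum to $\sum_{\mf q}\rho(\mf q)c_{\mf q}(v)$, where $\rho$ is supported on $\Nm\mf q\ll X^{1/2-\epsilon}$ and $\rho(\mf q)\ll\tau(\mf q)^{O(1)}\mathcal L^{O(1)}/\Nm\mf q$. The part with $\Nm\mf q\ge X^\epsilon$ is negligible by Lemma \ref{LS}. The rest is of type (i), by \eqref{orth}. \qed

\section{Type II estimates with polynomial bounds}\label{s5}

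\subsection{Dual functions}
Let $N^\epsilon\ll Z\ll N^{1/2-\epsilon}$, and put $M=\lceil4\sqrt nN/Z\rceil$ and $H=\lfloor M/Z\rfloor$. Thus $HZ\asymp M$, $HZ^2\asymp N$ and $HN\asymp M^2$. For $z=(a,b)$ and $m=(m_1,m_2)$ put
\[x_z(m)=am_1-nbm_2,\qquad y_z(m)=bm_1+am_2 .\]
These are the coordinates of $(a+b\sqrt{-n})(m_1+m_2\sqrt{-n})$.

\begin{definition}
A \emph{dual function} is a function $D=\E_{z\in[\pm Z]^2}F_z$ on $\Z^2$, where
\[F_z(m)=\alpha(z)f_a(x_z(m))\,g_b(y_z(m)).\]
Here $\alpha,f_a,g_b$ are $1$-bounded, $f_a$ and $g_b$ are supported on $[\pm N]$, and $\alpha$ is supported on $\max(|a|,|b|)\ge Z/2$.
\end{definition}

Each $F_z$ is supported on $[\pm M]^2$. We let $f$ depend on $a$ and $g$ on $b$ because of the identity
\begin{equation}\label{closed}\Delta_{(h,0)}F_z=|\alpha(z)|^2\,(\Delta_{ah}f_a)(x_z)\,(\Delta_{bh}g_b)(y_z).\end{equation}
It shows that $\E_z\Delta_{(h,0)}F_z$ is again a dual function.

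\begin{proposition}\label{dual}
Let $N^{-c}\le\eta\le\frac12$. If $\sum_m|D(m)|\ge\eta M^2$, then $\|f_a\|_{\AP},\|g_b\|_{\AP}\gg\eta^{O(1)}$ for some $a$ and $b$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{typeII}, assuming Proposition \ref{dual}]
Deleting from $\alpha$ and $\beta$ the ideals with $\tau>T$ changes the sum by $O(N^2\mathcal L^{O(1)}/T)$. Take $T$ to be a small negative power of the bracket in \eqref{ctl}. We may then assume that $\alpha,\beta$ are $1$-bounded.

Consider the factorisations $(v)=\mf{ab}$ with $\mf a$ in a given class, and fix an ideal $\mf c\subseteq\Z[\sqrt{-n}]$ in the inverse class. Each factorisation corresponds to exactly $|\OO^*|$ pairs $z\in\mf c$, $m\in\bar{\mf c}$ with $(z)=\mf{ac}$, $(m)=\mf b\bar{\mf c}$ and $zm=v\Nm\mf c$. Split $z$ into dyadic ranges. Our sum is then bounded by $O(\mathcal L)$ terms of the form $O(Z^2\sum_m|D(m)|)$, with $f_a=f(\cdot/\Nm\mf c)$, $g_b=g(\cdot/\Nm\mf c)$, and $N\cdot\Nm\mf c$ in place of $N$. Proposition \ref{dual} now gives \eqref{ctl}.
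\end{proof}

For the rest of the section, $U\la V$ means $U\ll\eta^{-O(1)}V$, and \emph{many} means a proportion $\ga1$. In each lemma the exponents in the conclusion depend on those in the hypothesis. The lemmas are used $O(1)$ times in succession, so for small $c$ both $Z$ and $H$ exceed every quantity $\la1$ that arises. We write $C$ for a large constant chosen in terms of earlier exponents.

Call $\theta\in\R/\Z$ \emph{major at scale $T$} if $\|q\theta\|\la1/T$ for some $1\le q\la1$. Such $\theta$ are covered by $\la1$ intervals of length $\eta^C/T$. We use the following case of \cite[Lemma 4.5]{GT}.

\begin{lemma}\label{vino}
If $\|\theta_2t^2+\theta_1t+\theta_0\|\la1/H$ for many $t\in[\pm Z]$, then $\theta_j$ is major at scale $HZ^j$ for $j=1,2$.
\end{lemma}

\begin{lemma}\label{nu}
Let $H\la H'\le H$ and $1\le q\la1$. Let $\nu$ be the law of $qa(h-h')$, for independent uniform $a\in[\pm Z]$ and $h,h'\in[\pm H']$. Let $G_j$ be $1$-bounded functions supported on $[\pm M]$, with $j$ drawn from any distribution. If $\E_j\E_{k\sim\nu}\sum_t\Delta_kG_j(t)\ga M$, then $\E_j|\hat G_j(\theta)|^2\ga M^2$ for some $\theta$ which is major at scale $M$.
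\end{lemma}
\begin{proof}
We have $\E_{k\sim\nu}\sum_t\Delta_kG_j(t)=\int\hat\nu|\hat G_j|^2$, where $\hat\nu(\theta)=\E_a|\E_he(qah\theta)|^2\ge0$. The set where $\hat\nu\le\eta^C$ contributes $O(\eta^CM)$. By Lemma \ref{vino}, all other $\theta$ are major, and so have total measure $\la1/M$.
\end{proof}

Put $\rr_z=(nb,a)$ and $\sv_z=(a,-b)$. Then $x_z(\rr_z)=y_z(\sv_z)=0$ and $x_z(\sv_z)=y_z(\rr_z)=|z|^2:=a^2+nb^2$. The $z$ with $\gcd(a,nb)>\eta^{-C}$ have proportion $O(\eta^C)$, so we may delete them from the support of $\alpha$ when convenient. For the remaining $z$ in that support,
\begin{equation}\label{mult}x_z\text{ and }y_z\text{ take each value }\la H\text{ times on }[\pm O(M)]^2 .\end{equation}

\subsection{Control by a Gowers norm}
For probability measures $\mu_1,\dots,\mu_d$ on $\Z^2$, put
\[\|\beta\|_{\mu_1,\dots,\mu_d}^{2^d}=M^{-2}\sum_m\E_{k_i,k_i'\sim\mu_i}\Delta_{k_1-k_1'}\cdots\Delta_{k_d-k_d'}\beta(m)\ge0 .\]
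Let $\mu_{1,z}$ and $\mu_{2,z}$ be the laws of $h\rr_z$ and $h\sv_z$, with $h$ uniform on $[\pm H']$, where $H'\le H$. Let $\beta$ be $1$-bounded and supported on $[\pm M]^2$. Shifting $m$ by $h\rr_z+h'\sv_z$ and applying Cauchy--Schwarz twice gives, uniformly in $H'$,
\begin{equation}\label{rect}\Big|M^{-2}\sum_m\beta(m)D(m)\Big|^4\ll\E_z\|\beta\|^4_{\mu_{1,z},\mu_{2,z}}.\end{equation}

We quote the concatenation theorem of Kravitz, Kuca and Leng \cite[Corollary 6.4]{KKL}, in the form \cite[Lemma 5.5]{GS}. That form is stated over $\Z$, and it transfers to $\Z^2$ by the map $m\mapsto m_1+CMm_2$.

\begin{lemma}\label{concat}
Let $\ell$ be a fixed power of $2$. There is $t=t(\ell)$ such that if $\E_z\|\beta\|^4_{\mu_{1,z},\mu_{2,z}}\ga1$, then $\E_{z_1,\dots,z_t}\|\beta\|_\Omega^{2^d}\ga1$. Here $\Omega$ is the list of the $d=2\binom t\ell$ measures $\mu_{j,z_{i_1}}*\cdots*\mu_{j,z_{i_\ell}}$ with $j\in\{1,2\}$ and $i_1<\dots<i_\ell$.
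\end{lemma}

\begin{lemma}\label{gowers}
If $\sum_m|D(m)|\ga M^2$, then for some $s=O(1)$ we have
\begin{equation}\label{Us}\sum_{m_2}\|D(\cdot,m_2)\|_{U^s}^{2^s}\ga M^{s+2}.\end{equation}
\end{lemma}
\begin{proof}
We have $\sum|D|^2\ga M^2$, so \eqref{rect} with $\beta=\overline D$ and $H'=H$ gives the hypothesis of Lemma \ref{concat} for $D$.

For each measure $\mu$ in the list $\Omega$ we have $\E\|\mu\|_2^2=\int P(\xi)^\ell d\xi$, where $P(\xi)=\E_z|\hat\mu_{j,z}(\xi)|^2$. Let $N^{-c}\le\lambda\le\frac12$. Apply Lemma \ref{vino} in $a$ and in $b$, with $\lambda$ in place of $\eta$. It shows that $\{P\ge\lambda\}$ has measure $\ll\lambda^{-O(1)}M^{-2}$. Hence $\E\|\mu\|_2^2\ll M^{-2}$ if $\ell$ is a large enough constant.

By Markov's inequality there are $z_1,\dots,z_t$ with $\|D\|_\Omega\ga1$ and $\|\mu\|_2^2\la M^{-2}$ for all $\mu\in\Omega$. Cauchy--Schwarz in the $d$ differences gives $\sum_{\mathbf k\in(\Z^2)^d}|\sum_m\Delta_{\mathbf k}D(m)|^2\ga M^{2d+4}$. That is, $\|D\|_{U^s}^{2^s}\ga M^{2s+2}$ with $s=d+1$. The Gowers--Cauchy--Schwarz inequality in the first coordinate, followed by the AM--GM inequality, bounds $\|D\|_{U^s}^{2^s}$ by $O(M^s)$ times the left side of \eqref{Us}.
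\end{proof}

\subsection{Large frequencies are major}

\begin{lemma}\label{linear}
Suppose that $|\hat D(\xi_1,\xi_2)|\ga M^2$. Then $\xi_1$ and $\xi_2$ are major at scale $M$. Moreover, for many $a$ there is $\theta_a$, major at scale $N$, with $|\hat f_a(\theta_a)|\ga N$. The same holds for $g_b$, for many $b$.
\end{lemma}
\begin{proof}
For many $z$ satisfying \eqref{mult} we have $|\hat F_z(\xi)|\ga M^2$. Shift $m$ by $h\sv_z$ and average over $|h|\le H$. By \eqref{mult} and Cauchy--Schwarz,
\[\sum_x\big|\E_hf_a(x+h|z|^2)e(h\xi\cdot\sv_z)\big|^2\ga N.\]
So by Parseval, for many $a$,
\[\int|\hat f_a(\theta)|^2\,\E_b\big|\E_he\big(h(a\xi_1-b\xi_2-\theta(a^2+nb^2))\big)\big|^2d\theta\ga N .\]
Since $\int|\hat f_a|^2\ll N$, we may restrict to those $\theta$ for which
\begin{equation}\label{poly}\|a\xi_1-b\xi_2-\theta(a^2+nb^2)\|\la1/H\end{equation}
for many $b$. By Lemma \ref{vino}, each such $\theta$ is major at scale $N$, and $\xi_2$ is major at scale $M$. These $\theta$ have measure $\la1/N$, so one of them satisfies $|\hat f_a(\theta)|\ga N$.

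Clearing denominators in \eqref{poly} and pigeonholing, we find $q\la1$ with $\|qa\xi_1\|\la1/H$ for many $a$. So $\xi_1$ is major as well. For $g_b$, use $\rr_z$ in place of $\sv_z$ and interchange the roles of $a$ and $b$.
\end{proof}

\begin{lemma}\label{onevar}
Let $G$ be $1$-bounded and supported on $[\pm M]$, and suppose that
\[\Big|\sum_mD(m)e(\xi m_1)G(m_2)\Big|\ga M^2.\]
\begin{enumerate}
\item[(i)] There is $\xi'$ with $|\hat D(\xi,\xi')|\ga M^2$.
\item[(ii)] If $\xi=0$, then $|\hat G(\theta)|\ga M$ for some $\theta$ which is major at scale $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $U(m_2)=\E_{|m_1|\le M}D(m)e(\xi m_1)$, so that $\sum|U|^2\ga M$. Apply \eqref{rect} with $\beta(m)=1_{|m_1|\le M}e(\xi m_1)\overline{U(m_2)}$ and $H'=\lfloor\eta^CH\rfloor$. The phase cancels, and the sum over $m_1$ equals $2M+1+O(\eta^CM)$. The second coordinates of $\rr_z$ and $\sv_z$ are independent. So, with $\nu$ as in Lemma \ref{nu} for $q=1$,
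\[\E_{k,l\sim\nu}\sum_t\Delta_k\Delta_lU(t)\ga M .\]
Lemma \ref{nu} gives $\theta$ with $\E_{l\sim\nu}|\widehat{\Delta_lU}(\theta)|^2\ga M^2$. Expanding the square, we get $\sum_j\E_{l\sim\nu}\sum_t\Delta_l\Delta_jU(t)\ga M^2$, since the summand for each $j$ is nonnegative. A second use of Lemma \ref{nu} gives $\theta'$ with
\[M^3\la\sum_j|\widehat{\Delta_jU}(\theta')|^2=\int|\hat U(\theta)|^2|\hat U(\theta+\theta')|^2d\theta\ll M\|\hat U\|_\infty^2 .\]
This proves (i).

(ii) We may assume \eqref{mult} on the support of $\alpha$. For $|x|\le N$ put
\[f_a^*(x)=\E_b\,\alpha(z)\sum_{m:\ x_z(m)=x}g_b(y_z(m))G(m_2),\]
and put $f_a^*(x)=0$ otherwise. Then $|f_a^*|\le T$ for some $T\la H$. The hypothesis reads $|\E_a\sum_xf_a(x)f^*_a(x)|\ga HN$. By Cauchy--Schwarz it remains true with $\overline{f_a^*}/T$ in place of $f_a$.

Apply (i) and Lemma \ref{linear} to this new dual function. For many $a$ we obtain $|\hat f_a^*(\theta_a)|\ga HN$ with $\|q\theta_a\|\la1/N$. By pigeonholing, $q\la1$ does not depend on $a$. So the hypothesis also holds when $f_a(x)$ is a suitable unimodular multiple of $1_{|x|\le N}e(\theta_ax)$ for these $a$, and zero for the other $a$.

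With this choice of $f_a$, \eqref{mult} gives
\[\sum_m|F_z(m+qh\sv_z)-F_z(m)|\la(|h|/H)M^2\qquad\text{for }q|h|\le H.\]
Taking $H'=\lfloor\eta^CH\rfloor$, we may therefore replace $G(m_2)$ by $\E_{|h|\le H'}G(m_2+qhb)$. Cauchy--Schwarz gives $\E_b\sum_t|\E_hG(t+qhb)|^2\ga M$, and Lemma \ref{nu} concludes the proof.
\end{proof}

\begin{lemma}\label{rows}
Let $E\subseteq[\pm M]$ with $|E|\ga M$. Suppose that $|\sum_{m_1}D(m_1,t)e(\phi(t)m_1)|\ga M$ for all $t\in E$. Then $\phi(t)$ is major at scale $M$ for many $t\in E$, and $\|\hat D\|_\infty\ga M^2$.
\end{lemma}
\begin{proof}
Square, apply Cauchy--Schwarz in $z$, and sum over $t$. This gives
\[\sum_{|h|\le2M}\sum_mD_h(m)1_E(m_2)e(-h\phi(m_2))\ga M^3,\]
where $D_h=\E_z\Delta_{(h,0)}F_z$ is a dual function by \eqref{closed}. By Lemma \ref{onevar}(ii), for many $h$ there is a major $\theta_h$ with $|\sum_{t\in E}e(\theta_ht-h\phi(t))|\ga M$. By pigeonholing we may take $\theta_h$ independent of $h$. Squaring and summing over all $|h|\le2M$, we get
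\[\sum_{t,t'\in E}\min\big(M,\|\phi(t)-\phi(t')\|^{-1}\big)\ga M^3 .\]
So $\|\phi(t)-\phi(t')\|\la1/M$ for many pairs $(t,t')$. Hence there is $\xi$ with $\|\phi(t)-\xi\|\le\eta^C/M$ for many $t\in E$. For these $t$ we have $|\sum_{m_1}D(m_1,t)e(\xi m_1)|\ga M$. Lemma \ref{onevar}(i) gives $|\hat D(\xi,\xi')|\ga M^2$ for some $\xi'$, and Lemma \ref{linear} shows that $\xi$ is major.
\end{proof}

\subsection{Degree lowering}
The next proof follows the scheme of \cite[Section 6]{PP}. Write $\mathcal C$ for complex conjugation, and put $\hh^\omega=(h_1^{\omega_1},\dots,h_k^{\omega_k})$ for $\omega\in\{0,1\}^k$. If each $b_i$ is $1$-bounded and independent of $h_i$, then $k$ applications of Cauchy--Schwarz give
\begin{equation}\label{boxcs}\Big|\E_\hh G(\hh)\prod_ib_i(\hh)\Big|^{2^k}\le\E_{\hh^0,\hh^1}\prod_\omega\mathcal C^{|\omega|}G(\hh^\omega).\end{equation}

\begin{lemma}\label{lower}
If \eqref{Us} holds for some $s\ge3$, then it holds for $s-1$.
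\end{lemma}
\begin{proof}
Put $k=s-2$. In this proof all differences are taken in the first variable. Since $\|G\|_{U^2}^4\le\|\hat G\|_\infty^2\|G\|_2^2$, there is a set $\mathcal H$ of many pairs $(\hh,t)\in[\pm2M]^k\times[\pm M]$, with frequencies $\phi(\hh,t)$, such that
\begin{equation}\label{freq}\Big|\sum_x\Delta_\hh D(x,t)e(\phi(\hh,t)x)\Big|\ga M .\end{equation}

Fix a $t$ which occurs with many $\hh$, and sum \eqref{freq} over these $\hh$ with suitable unimodular coefficients. In $\Delta_\hh D(x,t)$, every factor except $\mathcal C^kD(x+\sum h_i,t)$ is independent of some $h_i$. Expand that factor as an average over $z$, and apply \eqref{boxcs} for each $(x,z)$. The resulting terms are nonnegative, so we may extend the sum to all $x\in\Z$ and then shift $x$ by $-\sum h_i^1$.

We find many triples $(\hh^0,\hh^1,t)$ such that $(\hh^\omega,t)\in\mathcal H$ for all $\omega$, and
\[\Big|\sum_x\E_z\Delta_{\hh^0-\hh^1}F_z(x,t)\,e(\tilde\phi x)\Big|\ga M,\qquad\text{where }\tilde\phi=\sum_\omega(-1)^{|\omega|}\phi(\hh^\omega,t).\]
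By \eqref{closed}, $\E_z\Delta_{\hh^0-\hh^1}F_z$ is a dual function. So Lemma \ref{rows} shows that $\tilde\phi$ is major at scale $M$ for many of these triples. Pigeonhole so that $\tilde\phi$ is within $\eta^C/M$ of a constant, and then fix $\hh^1$. It follows that \eqref{freq} holds for many $(\hh,t)$ with $\phi(\hh,t)$ replaced by $\sum_i\phi_i(\hh,t)$, where $\phi_i$ is independent of $h_i$.

Square this and sum over all $\hh\in[\pm2M]^k$. For many $t$ we get
\[\sum_{x,l}\sum_\hh\Delta_\hh\Delta_lD(x,t)\,e\Big(-l\sum_i\phi_i(\hh,t)\Big)\ga M^{k+2}.\]
Apply \eqref{boxcs} for each $(x,l)$, keeping only the factor $\mathcal C^k\Delta_lD(x+\sum h_i,t)$. This gives
\[\sum_{\hh^0,\hh^1}\Big|\sum_x\Delta_{\hh^0-\hh^1}D(x,t)\Big|^2\ga M^{2k+2}.\]
Hence $\|D(\cdot,t)\|_{U^{k+1}}^{2^{k+1}}\ga M^{k+2}$ for many $t$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dual}]
Lemmas \ref{gowers} and \ref{lower} give \eqref{Us} with $s=2$. So the hypothesis of Lemma \ref{rows} holds, and $\|\hat D\|_\infty\ga M^2$. By Lemma \ref{linear}, some $f_a$ satisfies $|\hat f_a(\theta)|\ga N$ with $\|q\theta\|\la1/N$ and $q\la1$. Splitting into classes modulo $q$ and summing by parts gives $\|f_a\|_{\AP}\ga1$. The same applies to some $g_b$.
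\end{proof}

\section{Computing the asymptotics}\label{s6}

\subsection{Proof of Theorem \ref{gpc}}
Let $R=\mathcal L^B$ with $B$ large in terms of $A$. Let $\rho$ be the residue of $\zeta_K$ at $1$, and put
\[\Lambda_R(v)=\rho^{-1}\sum_{\Nm\mf q\le R}\frac{\mu(\mf q)}{\varphi(\mf q)}c_{\mf q}(v).\]
By \eqref{orth}, this is a weight as in Proposition \ref{decomp}(i), with $\alpha\ll\mathcal L^2$. It is tame: if $j$ is the least positive integer in $\mf d$, then $\mf d$ contains $O(N/j)$ points of any row or column, and at most $\tau(j)^2$ ideals share a value of $j$. None of these bounds depends on $B$.

We use Mitsui's theorem \cite{Mit} (see \cite[Section 1.2]{Kai}). For $m\le R$, it states that the sum of $\Lambda$ over the points of a class $a+m\OO$ in a rectangle within $|v|\ll N$ is
\[\frac{m^21_{(a,m)=1}}{\rho\,\varphi(m\OO)}\times(\text{the number of these points})+O_{A',B}(N^2\mathcal L^{-A'})\]
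for every $A'$. If $m^2\le R$, then the terms $\mf q\mid m$ of $\Lambda_R$ give exactly this main term. The other terms are periodic with mean zero on the class, so they contribute $O(NR^{O(1)})$. Using \eqref{box} with $T=R^{1/10}$, and then Corollary \ref{stash}, we obtain
\[\|\Lambda-\Lambda_R\|_\square\ll_B\mathcal L^{O(1)}R^{-c}.\]

We may thus replace $\Lambda(x^2+ny^2)$ by $\Lambda_R(v)$. By the Siegel--Walfisz theorem, the sum becomes $N^2\rho^{-1}\sum_{\Nm\mf q\le R}a(\mf q)$, up to an acceptable error. Here $a(\mf q)$ is $\mu(\mf q)/\varphi(\mf q)$ times the mean of $c_{\mf q}(v)$ over reduced residues $x,y$ modulo $\Nm\mf q$. This function is multiplicative over distinct rational primes.

Let $p\nmid2n$. Then $p$ never divides $v$, and if $p$ splits then each prime above it divides $v$ with probability $1/(p-1)$. So $a(\mf q)\ll p^{-2}$ for $\mf q\mid p$ with $\mf q\neq\OO$. Hence $\sum|a(\mf q)|\Nm\mf q^{1/4}<\infty$, and completing the series costs $O(R^{-1/4})$. Its Euler factor at any $p$ is $\sigma_p\prod_{\mf p\mid p}(1-1/\Nm\mf p)^{-1}$, so its sum is $\rho\kappa_n$. \qed

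\subsection{Zeros of Hecke $L$-functions}
Write a Hecke character as $\psi=\psi_0\Nm^{it}$, where $\psi_0$ has $t=0$. Let $d\psi$ be counting measure in $\psi_0$ times $dt/2\pi$. The set $\X(R)=\{\psi:C(\psi)\le R\}$ has measure $R^{O(1)}$. From now on, for $w$ on ideals and $U$ on $(0,\infty)$, we put
\[\hat w(\psi)=\sum_{\mf a}\frac{w(\mf a)\overline{\psi(\mf a)}}{\Nm\mf a},\qquad\tilde U(\psi)=1_{\psi_0=1}\int_0^\infty U(s)s^{-it}\frac{ds}s .\]
We identify $U$ with the function $U(\Nm\mf a)=\int\tilde U(\psi)\psi(\mf a)\,d\psi$ on ideals.

We quote two facts about the zeros $\beta+i\gamma$, with $0<\beta<1$ and $|\gamma|\le2R$, of the functions $L(s,\psi_0)$ with $\psi_0\in\X(R)$.
\begin{enumerate}
\item[(Z1)] In total, $O(R^{O(\lambda)})$ of them have $\beta\ge1-\lambda$. This is the case $\mathrm{GL}_1$ of the log-free estimate of Thorner and Zaman \cite{TZ}; compare \cite[Section 2]{Mer}.
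\item[(Z2)] All of them have $\beta\le1-c/\log R$.
\end{enumerate}
The classical zero-free region \cite[Theorem 5.35]{IK} gives (Z2), except possibly for real zeros of real characters. By Stark's theorem \cite{St}, such a zero would be a zero of a Dirichlet $L$-function, and these have no zeros with $\beta>7/8$ by \cite{OAI}. (Alternatively, \cite{Liu} gives a zero-free half-plane for all Hecke characters of finite order.)

\begin{lemma}\label{gallagher}
Let $V$ be a bump function and put $U=V(\cdot/M)$. If $\lambda>0$ is small and $M$ is large in terms of $\lambda$, then
\[\int_{\X(M^\lambda)}\big|\widehat{\Lambda'U}-\tilde U\big|\,d\psi\ll e^{-c/\lambda}.\]
\end{lemma}
\begin{proof}
Put $R=M^\lambda$. By the explicit formula, for every $j$ the integrand is
\[\ll_jM^{-1/3}+\sum M^{\beta-1}(1+|\gamma-t|)^{-j},\]
where the sum is over the nontrivial zeros of $L(s,\bar\psi_0)$. After integration, the first term and the zeros with $|\gamma|>2R$ contribute $o(1)$. The other zeros contribute $\ll\sum M^{\beta-1}$. By (Z1), (Z2) and partial summation, this is $\ll(R^{O(1)}/M)^{c/\log R}\ll e^{-c/\lambda}$.
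\end{proof}

\subsection{Comparing primes with almost primes}

\begin{proposition}\label{compare}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large $N$. Let $k\le u+1$. For $i\le k$ let $U_i=V_i(\cdot/M_i)$, where the $V_i$ are bump functions supported on $[\frac12,2]$, $M_i\ge N^{1/u}$ and $M:=\prod M_i\ll X$. Let $w=(\Lambda'U_1)*\cdots*(\Lambda'U_k)$, and let $U$ be the Mellin convolution of $U_1,\dots,U_k$. Then there is a function $\Omega=O(\eps)$, supported on norms $\asymp M$, with
\[\|w-\Lambda'\cdot(U+\Omega)\|_\square\ll N^{-\delta}.\]
\end{proposition}
\begin{proof}
Let $R=N^\lambda$, with $\lambda$ small in terms of $u$ and $\eps$. We may assume that $\eps$ is small. Choose bump functions $U'$ and $U''$ of $s/M$ such that $U'=1$ on $[2^{-k}M,2^kM]$ and $U''=1$ on the support of $U'$. Put $\mathcal Z=\widehat{\Lambda'U''}-\tilde U''$.

We have $\hat w=\prod\widehat{\Lambda'U_i}$ and $\tilde U=\prod\tilde U_i$, and all the factors are $O(1)$. So Lemma \ref{gallagher} gives
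\[\|\hat w-\tilde U\|_{L^1(\X(R))}\le\eps,\qquad\|\mathcal Z\|_{L^1(\X(R^2))}\le\eps .\]
Since $C(\psi\bar\psi')\le C(\psi)C(\psi')$, a Neumann series produces $h\in L^1$, supported on $\X(R)$, with
\begin{equation}\label{gram}h+\mathcal Z*h=\hat w\ \text{ on }\X(R),\qquad\|h-\tilde U\|_1\ll\eps .\end{equation}
Here $*$ denotes convolution on the group of characters. Put $J(\mf a)=\int h(\psi)\psi(\mf a)\,d\psi$, so that $J=U+O(\eps)$, and put $w'=\Lambda'U'J$. Then $w'=\Lambda'\cdot(U+\Omega)$ with $\Omega$ as required. It remains to bound $\|w-w'\|_\square$.

The prime factors of the ideals in the supports of $w$ and $\Lambda'U''$ have norm greater than $R^2$, so they divide no conductor that arises. By \eqref{gram}, on $\X(R)$ we have
\[\widehat{\Lambda'U''J}=(\mathcal Z+\tilde U'')*h=\hat w-h+\tilde U''*h .\]
Convolve this with $\tilde U'$, which is supported on $\psi_0=1$ and decays rapidly in $t$. We have $\tilde U'*\tilde U''=\tilde U'$ and $\tilde U'*\hat w=\hat w$. Therefore, for every $j$,
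\begin{equation}\label{match}\hat w'(\psi)=\hat w(\psi)+O_j(R^{-j})\qquad\text{for }\psi\in\X(R^{1/2}).\end{equation}

The weight $w-w'$ is $O(\mathcal L^{O(1)})$ pointwise. Consider its sum over a set \eqref{box} with $T=R^{1/20}$. At a cost of $O(N^2\mathcal L^{O(1)}/T)$, replace the rectangle by a function $\Theta$ which is smooth at scale $N/T$ and vanishes for $|v|\le N/T$. Expand $\Theta(v)|v|^2/N^2$ in the functions $(v/|v|)^\ell|v|^{2it}$. The coefficients have total mass $T^{O(1)}$, and those with $\max(|\ell|,|t|)>T^2$ contribute $O(N^{-10})$. Since $w-w'$ is supported on ideals prime to $m$, we may expand the residue classes in characters of $(\OO/m\OO)^*$.

Each resulting sum over $v\in\OO$ vanishes unless the product character is trivial on units. In that case, detecting principal ideals by class group characters expresses it through $O(1)$ values of $\hat w-\hat w'$ at characters of size $\ll T^8$. So \eqref{match} gives $\|w-w'\|_{\AP}\ll\mathcal L^{O(1)}/T$.

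Finally, replacing $\Lambda'$ by $\Lambda$ changes $w$ and $\Lambda'U'$ by negligible weights. So both are decomposable, by Proposition \ref{decomp}(ii). Now $w'$ is a combination, of total mass $O(1)$, of twists of $\Lambda'U'$ by characters of size at most $R$. It is therefore decomposable too, with constants independent of $\lambda$. Corollary \ref{stash} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $P=N^{2/u}$, and let $\varpi$ be the indicator of the prime ideals of norm greater than $P$. The indicator that $|v|^2$ has no prime factor up to $P$ equals $\sum_{1\le k\le u+1}\varpi^{*k}/k!$, apart from $O(N^2P^{-1/2})$ points at which both are $O(1)$. The exceptional $v$ are divisible by an inert prime exceeding $P^{1/2}$, or by the square of a prime ideal of norm exceeding $P$.

Take a smooth dyadic partition of unity, and keep the pieces at scales $M\ge2P$, or at scales $M\ge P/4$. This gives functions $\varpi^-\le\varpi\le\varpi^+$. Each is a sum over dyadic $M$ of terms $(\log M)^{-1}\Lambda'V_M(\cdot/M)$, with $V_M$ a bump function.

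Expand $(\varpi^\pm)^{*k}$, apply Proposition \ref{compare} to each of the $O(\mathcal L^k)$ terms, and sum over $A\times B$. A given $v$ lies in the support of $O(\mathcal L^{k-1})$ of the functions $\Omega$, and each has coefficient $O(\mathcal L^{-k})$. So for some $\delta_0>0$, which we may take to be at most $\eps$,
\[\sum_{A\times B}\sum_k\frac{(\varpi^\pm)^{*k}}{k!}=\sum_{A\times B}\Lambda'(v)\big(\mathcal U^\pm(|v|^2)+O(\eps/\mathcal L)\big)+O(N^{2-\delta_0}),\]
where $\mathcal U^\pm$ is the corresponding sum of Mellin convolutions. Substitute $s^{t_i}$ for the $i$th variable in these convolutions. For $N^{2-\delta_0}\le s\le X$ we obtain
\[\mathcal U^\pm(s)\log s=\sum_{k\ge1}\frac1{k!}\int_{\substack{t_1+\dots+t_k=1\\ t_i\ge1/u}}\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k}+O(\eps)=u\omega(u)+O(\eps),\]
by the standard formula for Buchstab's function.

The points with $|v|^2<N^{2-\delta_0}$ contribute $O(N^{2-\delta_0})$. Also $\Lambda'(v)/\log|v|^2$ is the indicator that $x^2+ny^2$ is prime, outside $O(N)$ points. Hence, after decreasing $\delta_0$ if necessary,
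\[\Phi(A,B)=(u\omega(u)+O(\eps))\,\pi(A,B)+O(N^{2-\delta_0}).\]
The theorem follows on taking $\delta=\delta_0/2$ and rescaling $\eps$. \qed

\begin{proof}[Proof of Corollary \ref{thin}]
Fix $q\in B$ with $q>3$, and sieve the numbers $p^2+nq^2$ with $p\in A$ and $p\nmid nq$. The local density at a prime $\ell$ is $r(\ell)/(\ell-1)$, where $r(\ell)$ counts the nonzero roots of $x^2+nq^2$ modulo $\ell$. The condition on $n$ gives $r(2)=r(3)=0$, and $r(\ell)\le1+(\frac{-n}\ell)$ for $\ell\ge5$.

By \eqref{level}, the remainders for squarefree moduli up to $N^\theta$ sum to $O(|A|/\mathcal L^2)$. Take $u$ large in terms of $\theta$. The fundamental lemma of the sieve \cite[Section 6.4]{IK} then gives $\gg|A|/\mathcal L$ values of $p$ for which $p^2+nq^2$ has no prime factor up to $N^{2/u}$, uniformly in $q$. So $\Phi(A,B)\gg|A||B|/\mathcal L$. If $\delta$ is small enough, Theorem \ref{main} applies with $\eps=1/(2u\omega(u))$.
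\end{proof}

\end{document}
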